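\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Optimal regularity for sign-changing solutions]{Optimal regularity for sign-changing solutions of the porous medium equation near the heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bounded weak solutions, of arbitrary sign and in any dimension, of
$$
u_t-\Delta(|u|^{m-1}u)=f\in L^\infty,\qquad m>1 .
$$
When $m$ is close to $1$, we prove that $u$ is locally of class $C^{0,1/m}$ in space and time, and that the flux $\nabla(|u|^{m-1}u)$ is locally of class $C^{0,1/m}$ in space. These exponents are optimal, even for $f=0$. The main point is to show that degenerate zeros are no more singular than simple ones. This follows from an inequality for Gaussian quadratic forms.
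\end{abstract}

\maketitle

\section{Introduction}

This article determines the optimal regularity of bounded solutions of the porous medium equation
\begin{equation}\label{pme}\tag{$f$,$m$-pme}
u_t-\Delta u^m=f\in L^\infty,\qquad u^m:=|u|^{m-1}u,
\end{equation}
when $m>1$ is close to $1$. No sign condition is imposed on $u$ or on $f$.

Bounded solutions are H\"older continuous, by work of Caffarelli and Friedman \cite{CF} and of DiBenedetto and Friedman \cite{DF}. See \cite{Liao} for solutions that change sign and \cite{V} for the general theory. These proofs give a small, unspecified exponent, and the sharp estimates of \cite{AMU} for the inhomogeneous equation are expressed in terms of the unknown optimal exponent of the homogeneous one. For optimal results in Sobolev spaces we refer to \cite{Gess}.

More is known near the heat equation. Pimentel and Santos \cite{PS} obtained almost Lipschitz estimates along the zero level set. Ara\'ujo \cite{A}, whose paper is our starting point, considered nonnegative solutions. He showed that they are Lipschitz in space and $C^{0,1/2}$ in time, and that for $f=0$ they vanish at the free boundary to an order which tends to infinity as $m\to1$. For nonnegative solutions of the Cauchy problem with $(m-1)^2(d-1)<1$, where $d$ is the dimension, Bernstein's method bounds $\nabla u^q$ for a range of powers $q<m$, see \cite{B,DS}.

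Positivity is essential for these Lipschitz estimates, which all fail for the stationary solution $u^m=x_1$. In one dimension the flux $\nabla u^m$ satisfies a maximum principle. In higher dimensions, to our knowledge, it was not known for any $m>1$ whether the flux of a sign-changing solution is locally bounded. Nor was the optimal H\"older exponent of $u$ known.

A travelling wave suggests the answer. Let $V$ be defined near $0$ by
\begin{equation}\label{wave}
V'=1+|V|^{\frac1m-1}V,\qquad V(0)=0 .
\end{equation}
Then $u^m=V(x_1+t)$ defines a solution with $f=0$, and $\partial_1u^m=1+u$. Both $u$ and the flux are exactly $C^{0,1/m}$ across the moving zero set. We prove that no solution is worse:
$$
u\in C^{0,1/m}_{t,x},\qquad \nabla u^m\in L^\infty_tC^{0,1/m}_x\qquad\text{locally, for }1<m\le m_0(d).
$$
For $d\ge2$ some restriction on $m$ is necessary. At the focusing time, the solutions of Aronson and Graveleau \cite{AG} have $u^m=c|x|^{\gamma m/(m-1)}$, and $\gamma\to0$ as $m\to\infty$ by \cite{AGV}. Their flux is therefore unbounded for large $m$. Our $m_0$ is not explicit, and we do not determine the optimal exponent for larger $m$.

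Approximation by caloric functions cannot by itself reach the endpoint. Put $\ep=1-1/m$. At a simple zero, $u^m$ has a singularity of order $2-\ep$. At a zero where the flux also vanishes, $u^m$ may resemble a caloric polynomial of degree two, and the nonlinearity changes this degree by an amount which is again of order $\ep$. The two effects have the same size, and both disappear as $m\to1$. We therefore compute the second one. Over $1/\ep$ dyadic scales, the Hessian of the approximating polynomial follows an explicit ordinary differential equation in the space of symmetric matrices. Its long-time growth rate has to be compared with the number $1$. A contour integral shows that it is strictly smaller, in every dimension.

The first part of the proof uses Caffarelli's compactness method \cite{C}, as do \cite{A,PS}. The separation into degenerate and nondegenerate scales is familiar from gradient estimates for the $p$-Laplacian \cite{DF,IJS}. The idea of following the slow drift of a quadratic projection comes from work on semilinear blow-up \cite{FK} and on unstable free boundaries \cite{ASW}. At simple zeros we use the hodograph transform of \cite{KN}. It leads to a weighted equation related to those in the boundary regularity theory of \cite{JRX}.

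Section \ref{pre} contains the statements and the auxiliary results. In Section \ref{flux} we prove that the flux is H\"older continuous. Degenerate zeros are treated in Section \ref{sing}. Section \ref{reg} deals with simple zeros and completes the proof of the optimal estimate.

\section{Preliminaries and Main results}\label{pre}

\subsection*{Notations and intrinsic parabolic cylinders}
Throughout, $d\ge1$, $1<m\le2$ and
$$
\ep=1-\frac1m,\qquad v=u^m,\qquad b(s)=|s|^{-\ep}s .
$$
Thus $u=b(v)$, and the equation reads
\begin{equation}\label{eq}
\partial_tb(v)-\Delta v=f .
\end{equation}
We shall use the elementary inequalities
\begin{equation}\label{b}
|b(s)-b(s')|\le2|s-s'|^{1/m},\qquad |b(s)-b(s')|\le 2|s'|^{-\ep}|s-s'| .
\end{equation}
For $r,M,\theta>0$ we set
$$
G(r,M)=(-r^2M^{-\ep},0]\times B_r,\qquad G_r=G(r,1),\qquad G_r^\theta=(-r^\theta,0]\times B_r .
$$
If $v$ solves \eqref{eq} in $G(r,M)$, then
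\begin{equation}\label{scal}
M^{-1}v(r^2M^{-\ep}t,rx)
\end{equation}
solves \eqref{eq} in $G_1$, with source $r^2M^{-1}f(r^2M^{-\ep}t,rx)$.

We write $\|w\|_{q,U}=(|U|^{-1}\int_U|w|^q)^{1/q}$, and $\|w\|_{\infty,U}$ for the supremum norm. Affine functions depend on $x$ only. For $0<\alpha<1$, the norm of $C^{1+\alpha}(U)$ is the sum of the suprema over $U$ of $|w|$, $|\nabla w|$,
$$
\frac{|\nabla w(t,x)-\nabla w(s,y)|}{(|x-y|+|t-s|^{1/2})^\alpha}\qquad\text{and}\qquad\frac{|w(t,x)-w(s,x)|}{|t-s|^{(1+\alpha)/2}} .
$$

\begin{definition}
A bounded function $u$ is a weak solution of \eqref{pme} in $G_1$ if
$$
u\in C((-1,0];L^2_{loc}(B_1)),\qquad u^m\in L^2_{loc}((-1,0];W^{1,2}_{loc}(B_1)),
$$
and the equation holds in the sense of distributions. We then also call $v=u^m$ a solution of \eqref{eq}.
\end{definition}

\subsection{Main results}
In the following statements $u$ is a bounded weak solution of \eqref{pme} in $G_1$. The first estimate is uniform as $m\to1$.

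\begin{theorem}[H\"older continuity of the flux]\label{T1}
For each $0<\alpha<1$ there is $m_\alpha>1$, depending only on $d$ and $\alpha$, such that for $1<m\le m_\alpha$
$$
\|u^m\|_{C^{1+\alpha}(G_{1/2})}\le C .
$$
The constant $C$ depends only on $d$, $\alpha$, $\|u\|_{\infty,G_1}$ and $\|f\|_{\infty,G_1}$.
\end{theorem}

The second shows that, at a degenerate zero, $u^m$ vanishes to an order strictly larger than $2-\ep=1+1/m$.

\begin{theorem}[Growth at degenerate zeros]\label{T2}
There are $\kappa\in(0,1)$ and $m_0>1$, depending only on $d$, with the following property. Let $1<m\le m_0$ and
\begin{equation}\label{exps}
\lambda=2-\kappa\ep,\qquad \theta=2-\lambda\ep .
\end{equation}
If $u^m$ and $\nabla u^m$ vanish at $(t_0,x_0)\in G_{1/2}$, then
$$
\sup_{(t_0,x_0)+G^\theta_\rho}|u^m|\le C\rho^{\lambda}\qquad\text{for }0<\rho\le1/4 .
$$
The constant $C$ depends only on $d$, $m$, $\|u\|_{\infty,G_1}$ and $\|f\|_{\infty,G_1}$.
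\end{theorem}

Our main result is the following.

\begin{theorem}[Optimal local regularity]\label{T3}
There is $m_0>1$, depending only on $d$, such that for $1<m\le m_0$ and $(t,x),(s,y)\in G_{1/2}$,
\begin{align}
|u(t,x)-u(s,y)|&\le C\big(|x-y|^{1/m}+|t-s|^{1/m}\big),\label{main1}\\
|\nabla u^m(t,x)-\nabla u^m(t,y)|&\le C|x-y|^{1/m}.\label{main2}
\end{align}
The constant $C$ depends only on $d$, $m$, $\|u\|_{\infty,G_1}$ and $\|f\|_{\infty,G_1}$. None of the three exponents can be increased, even if $f=0$.
\end{theorem}

\begin{remark}
If $u\ge0$, then \eqref{main2} gives $|\nabla v|\le Cv^{1/(m+1)}$ in the interior. Hence $\nabla u$ is continuous across the free boundary as soon as $\ep<1/(m+1)$. Theorem \ref{T3} thus contains the Lipschitz estimate of \cite{A}, and it raises the time exponent there from $1/2$ to $1/m$.
\end{remark}

\subsection*{Auxiliary results}
We use three classical facts. For the first two see \cite{LSU,Lie}, and for the third see \cite{DP}.

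\smallskip
\noindent(A1) If $w\ge0$ is a weak subsolution of $w_t-\dv(a\nabla w)=K$ in $G_{2r}$, where $K\ge0$ is constant and $1/2\le a\le2$, then $\|w\|_{\infty,G_r}\le C(\|w\|_{2,G_{2r}}+r^2K)$.

\smallskip
\noindent(A2) Let $w,w_t,D^2w\in L^2_{loc}$ and $aw_t-\Delta w=g$ in $G_1$, with $a$ continuous and bounded between positive constants. Then for every $\alpha<1$,
$$
\|w\|_{C^{1+\alpha}(G_{1/2})}\le C(\|w\|_{\infty,G_1}+\|g\|_{\infty,G_1}),
$$
where $C$ depends on $d$, $\alpha$, and the bounds and modulus of continuity of $a$.

\smallskip
\noindent(A3) Let $|w|\le1$ in $G_1$. Suppose that for all $(t_0,x_0)\in G_{3/4}$ and $r\le1/4$ there is an affine $\ell$ with $\|w-\ell\|_{2,(t_0,x_0)+G_r}\le r^{1+\alpha}$. Then $\|w\|_{C^{1+\alpha}(G_{1/2})}\le C(d,\alpha)$.

\smallskip
We also need an energy estimate.

\begin{lemma}\label{energy}
Let $v$ solve \eqref{eq} in $G_1$ with $|v|\le5$. Let $\ell$ be affine and $\phi=v-\ell$. Then $v_t\in L^2_{loc}$ and
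$$
\int_{G_{1/2}}\big(|\nabla\phi|^2+\phi_t^2\big)\le C(d)\int_{G_1}\big(\phi^2+|\phi|\,|b(v)-b(\ell)|+f^2\big).
$$
\end{lemma}

\begin{proof}
We have $\partial_tb(v)-\Delta\phi=f$. Test with $\zeta^2\phi$, where $\zeta$ is a cutoff function. The parabolic term is the time derivative of $\int_\ell^v(s-\ell)b'(s)\,ds$, a quantity between $0$ and $|\phi||b(v)-b(\ell)|$. This bounds $\nabla\phi$ in $G_{3/4}$.

Next average the equation over $(t-h,t)$ and test with $\zeta^2\partial_t\phi_h$, where $\phi_h$ is the average of $\phi$ and $\zeta$ is now supported in $G_{3/4}$. Since $b'\ge1/5$ on $[-5,5]$, the parabolic term is at least $\frac15\int\zeta^2(\partial_t\phi_h)^2$. After an integration by parts in time and Young's inequality, the other terms are controlled by the integral of $|\nabla\phi_h|^2+f_h^2$ over the support of $\zeta$. Let $h\to0$.
\end{proof}

\subsection*{Normalization regime}
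Translate an interior point to the origin and apply \eqref{scal}, first choosing $M$ large and then $r$ small. The new solution is defined in as large a cylinder as we wish, and both the solution and the source are as small as we wish. Once Theorem \ref{T1} is known, its gradient is small as well. The choices depend only on the data and on the distance to the parabolic boundary. By covering, it suffices to prove our estimates for solutions normalized in this way.

\section{Proof of Theorem \ref{T1}}\label{flux}

Affine functions are stationary solutions. We first show that the deviation from one of them is almost caloric, however small that deviation is. Fix $q=2+1/d$, so that $W^{1,2}(G_{1/2})$ embeds compactly in $L^q(G_{1/2})$.

\begin{lemma}\label{approx}
Given $\eta>0$ there is $\ep_0>0$ with the following property. Let $\ep\le\ep_0$, let $v$ solve \eqref{eq} in $G_1$, and suppose that for an affine $\ell$ and some $\delta>0$
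\begin{equation}\label{hyp}
|v|\le5,\qquad \|\ell\|_{\infty,B_1}+\delta=1,\qquad\|v-\ell\|_{q,G_1}\le\delta,\qquad|f|\le\ep_0\delta .
\end{equation}
Then there is a caloric function $h$ in $G_{1/2}$ with $\|(v-\ell)/\delta-h\|_{q,G_{1/2}}\le\eta$.
\end{lemma}

\begin{proof}
Suppose the conclusion fails along a sequence with $\ep_n\to0$ and $f_n/\delta_n\to0$ uniformly. Let $b_n$ be the corresponding nonlinearities, and put
$$
\phi_n=\frac{v_n-\ell_n}{\delta_n},\qquad w_n=\frac{b_n(v_n)-b_n(\ell_n)}{\delta_n},
$$
so that $\partial_tw_n-\Delta\phi_n=f_n/\delta_n$. We claim that $w_n-\phi_n\to0$ in $L^2(G_1)$ along a subsequence.

If $\delta_n$ stays away from zero this is clear, since $b_n(s)\to s$ locally uniformly. Otherwise we may assume that $\delta_n\to0$, $\ell_n\to\ell\not\equiv0$ and $v_n\to\ell$ almost everywhere. Write $w_n=\beta_n\phi_n$, where $\beta_n$ is a difference quotient of $b_n$. Then $\beta_n\to1$ almost everywhere, and $0\le\beta_n\le2|\ell_n|^{-\ep_n}$ by \eqref{b}. The right-hand side is eventually bounded in each $L^p$, so $\beta_n\to1$ in each $L^p$, $p<\infty$. As $\phi_n$ is bounded in $L^q$ and $q>2$, the claim follows.

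Lemma \ref{energy} now bounds $\phi_n$ in $W^{1,2}(G_{1/2})$. A subsequence converges in $L^q(G_{1/2})$, and its limit is caloric. This is a contradiction.
\end{proof}

\begin{proposition}[Improvement of flatness]\label{step}
Given $0<\beta<1$, there are $\rho,\ep_0\in(0,1)$ such that, if $\ep\le\ep_0$ and \eqref{hyp} holds, there is an affine $\ell'$ with $\|\ell'-\ell\|_{\infty,B_1}\le C(d)\delta$ and the following property. Setting
$$
\delta'=\rho^{1+\beta}\delta,\qquad M=\|\ell'\|_{\infty,B_\rho}+\delta',
$$
we have $G(\rho,M)\subset G_1$ and
$$
\|v-\ell'\|_{q,G(\rho,M)}\le\delta',\qquad \|v\|_{\infty,G(\rho,M)}\le5M .
$$
\end{proposition}

\begin{proof}
Here $C$ depends only on $d$. For $\rho\le1/16$, apply Lemma \ref{approx} with $\eta=\rho^{d+4}$ and let
$$
\ell'=\ell+\delta\big(h(0,0)+\nabla h(0,0)\cdot x\big).
$$
Interior estimates for $h$ give $\|\ell'-\ell\|_{\infty,B_1}\le C\delta$ and
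\begin{equation}\label{exc}
\|v-\ell'\|_{q,G_{4\rho}}\le C\rho^2\delta .
\end{equation}
We have $M\le C$, and also $M\ge\rho(1-C\delta)_++\rho^2\delta\ge c(\rho)>0$. If $\ep_0$ is small in terms of $\rho$, it follows that $1/2\le M^\ep\le2$, and that $1/2\le b'(s)\le2$ for $4M\le|s|\le5$. In particular $G(\rho,M)\subset G_{2\rho}$, with comparable volume, and
$$
\|v-\ell'\|_{q,G(\rho,M)}\le C\rho^2\delta .
$$

The functions $(\pm u-b(4M))_+$ are subsolutions to which (A1) applies, and they are comparable to $(\pm v-4M)_+$. Since $|\ell'|\le4M$ in $B_{4\rho}$, we get from \eqref{exc} that
$$
\sup_{G_{2\rho}}(|v|-4M)_+\le C\rho^2\delta .
$$
Choose $\rho$ so that $C\rho^2\le\rho^{1+\beta}$, and recall that $\delta'\le M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $\beta=(1+\alpha)/2$, and normalize so that $|v|\le1$ and $|f|\le\ep_0$ in $G_1$. Put $r_k=\rho^k$ and $\delta_k=r_k^{1+\beta}$. Starting from $\ell_0=0$, we construct affine functions $\ell_k$ such that, with $M_k=\|\ell_k\|_{\infty,B_{r_k}}+\delta_k$,
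$$
\|v-\ell_k\|_{q,G(r_k,M_k)}\le\delta_k,\qquad\|v\|_{\infty,G(r_k,M_k)}\le5M_k .
$$
Indeed, given $\ell_k$, the rescaling \eqref{scal} with parameters $(r_k,M_k)$ satisfies \eqref{hyp} with $\delta=\delta_k/M_k$, because $r_k^2\le\delta_k$. Proposition \ref{step} then provides $\ell_{k+1}$, with $\|\ell_{k+1}-\ell_k\|_{\infty,B_{r_k}}\le C\delta_k$.

The $\ell_k$ are therefore bounded, and $r_k^2\le M_k\le C$. For small $\ep$, the cylinder $G(r_k,M_k)$ contains $G_{r_k/2}$, and the ratio of their volumes is at most $Cr_k^{-2\ep}$. Hence
$$
\|v-\ell_k\|_{2,G_{r_k/2}}\le Cr_k^{1+\beta-\ep}\le Cr_k^{1+\alpha},
$$
provided that $\ep\le\beta-\alpha$. The same argument applies at every interior point, and (A3) concludes the proof.
\end{proof}

\section{Degenerate zeros}\label{sing}

Let $Z$ be a standard Gaussian vector in $\R^d$. For a symmetric matrix $A\neq0$ define
$$
X_A=Z\cdot AZ-\tr A,\qquad \mathcal H(A)=\E\big[(Z\otimes Z-I)\log|X_A|\big],
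$$
and put $\mathcal H(0)=0$. Since $\E[Z\otimes Z-I]=0$, we have $\mathcal H(cA)=\mathcal H(A)$ for all real $c\ne0$. If $|A|=1$, diagonalizing $A$ and conditioning on all coordinates but one shows that $\mathbb P(|X_A|\le s)\le C\sqrt s$. Consequently $\mathcal H$ is bounded, and it is continuous away from $0$.

\begin{lemma}\label{gauss}
Let $\tr A>0$.
\begin{itemize}
\item[(i)] If the least eigenvalue of $A$ is negative, and $e$ is a corresponding unit eigenvector, then $e\cdot\mathcal H(A)e\ge0$.
\item[(ii)] If $A\ge0$, then $\tr\mathcal H(A)<1$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $A=\operatorname{diag}(a_1,\dots,a_d)$ with $a_1\le\dots\le a_d$, and that $e=e_1$ in (i). Write $S=\tr A$ and $h_j=\E[(Z_j^2-1)\log|X_A|]$. In the upper half-plane, with the principal branch of the logarithm, let
$$
\Phi(z)=Sz+\sum_j\log(1-a_jz).
$$
For $z=2i\tau$ one has
$$
\E\,e^{i\tau X_A}=e^{-\Phi(z)/2},\qquad \E\big[(Z_j^2-1)e^{i\tau X_A}\big]=\frac{a_jz}{1-a_jz}\,e^{-\Phi(z)/2}.
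$$
We use the formula $\log|X|=\int_0^\infty(\cos\tau-\cos\tau X)\,d\tau/\tau$, whose truncations are bounded by $C(1+|\log|X||)$. It gives
\begin{equation}\label{fourier}
h_j=\operatorname{Re}\int_0^{i\infty}e^{-\Phi(z)/2}\,d\log(1-a_jz).
\end{equation}

\smallskip
\noindent\textit{Step 1. Deformation of the contour.}
We move to the path of steepest descent, a standard device for Gaussian quadratic forms. Write $z=\xi+i\eta$ with $\eta>0$. Since
$$
\Phi'(z)=S+\sum_{a_j\ne0}\frac1{z-1/a_j}
$$
has negative imaginary part, $\operatorname{Im}\Phi$ is strictly decreasing in $\xi$. Its limits as $\xi\to-\infty$ and $\xi\to+\infty$ are $S\eta+\pi n_-$ and $S\eta-\pi n_+$, where $n_\pm$ count the positive and the negative eigenvalues. Thus $\mathcal C=\{\operatorname{Im}\Phi=0\}$ is a smooth graph $\xi=\xi(\eta)$ over $0<\eta<\pi n_+/S$, and $\xi\to+\infty$ at the upper end. It starts at the origin, because $\Phi(z)=-\frac12|A|^2z^2+O(z^3)$. Along $\mathcal C$ the function $\Phi$ is real and $\Phi'\neq0$, so $\Phi$ increases from $0$ to $\infty$. Let $z(\sigma)\in\mathcal C$ be the point where $\Phi=\sigma$.

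The integrand in \eqref{fourier} is $O(|z|^{-3/2})$ at infinity in the first quadrant. We may therefore integrate along $\mathcal C$ instead. An integration by parts gives
\begin{equation}\label{rep}
h_j=\frac12\int_0^\infty\log|1-a_jz(\sigma)|\;e^{-\sigma/2}\,d\sigma .
\end{equation}

Fix $z\in\mathcal C$, and for real $s$ put
$$
L(s)=s|z|^2-2\xi,\qquad D(s)=|1-sz|^2=1+sL(s).
$$
Then $\partial_s\log(1-sz)=(s|z|^2-\xi-i\eta)/D(s)$. Hence the equation $\operatorname{Im}\Phi(z)=0$ takes the form
\begin{equation}\label{curve}
\sum_j\int_0^{a_j}\frac{sL(s)}{D(s)}\,ds=0 .
\end{equation}

\smallskip
\noindent\textit{Step 2. Proof of {\rm(i)}.}
If $D(a_1)<1$, then $L(a_1)>0$, and so $L>0$ on $[a_1,\infty)$. Every term in \eqref{curve} with $a_j\neq0$ is then positive, which is impossible. Thus $|1-a_1z|\ge1$ on $\mathcal C$, and $h_1\ge0$ by \eqref{rep}.

\smallskip
\noindent\textit{Step 3. Proof of {\rm(ii)}.}
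Now all $a_j\ge0$, and \eqref{curve} forces $\xi>0$. We have
$$
S\xi-\sum_j\log|1-a_jz|=\sum_j\int_0^{a_j}\frac{(s\xi-1)L(s)}{D(s)}\,ds .
$$
Adding \eqref{curve} multiplied by $|z|^2/(2\xi)-\xi$ completes the square:
$$
S\xi-\sum_j\log|1-a_jz|=\frac1{2\xi}\sum_j\int_0^{a_j}\frac{L(s)^2}{D(s)}\,ds>0 .
$$
Since $\sigma=S\xi+\sum_j\log|1-a_jz|$, it follows that $\sum_j\log|1-a_jz(\sigma)|<\sigma/2$. By \eqref{rep},
$$
\sum_jh_j<\frac14\int_0^\infty\sigma e^{-\sigma/2}\,d\sigma=1 .\qedhere
$$
\end{proof}

By compactness we can fix $\kappa\in(0,1)$, depending only on $d$, such that
\begin{equation}\label{kappa}
\kappa>\kappa_0:=\max\{\tr\mathcal H(A):A\ge0,\ \tr A=1\}.
\end{equation}

\begin{lemma}\label{ode}
Let $A(\sigma)$, $\sigma\ge0$, be a bounded solution of
\begin{equation}\label{slow}
A'=\kappa A-(\tr A)\,\mathcal H(A).
\end{equation}
Then $A(0)=0$.
\end{lemma}

\begin{proof}
Suppose $A(0)\ne0$. The trace satisfies $(\tr A)'=(\kappa-\tr\mathcal H(A))\tr A$, so it either vanishes identically or keeps a strict sign. In the first case $A=e^{\kappa\sigma}A(0)$, which is unbounded. In the second we may assume $\tr A>0$, since $-A$ also solves \eqref{slow}.

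Let $a_1(\sigma)$ be the least eigenvalue. Whenever $a_1<0$, its upper right derivative is at most $e\cdot A'e\le\kappa a_1$, by Lemma \ref{gauss}(i). So if $a_1$ is ever negative, it tends to $-\infty$. Otherwise $A\ge0$ for all $\sigma$, and $(\tr A)'\ge(\kappa-\kappa_0)\tr A$. In both cases $A$ is unbounded.
\end{proof}

From now on $\lambda$ and $\theta$ are given by \eqref{exps}, so that $\theta<2-\ep<\lambda<2$. The function
$$
v_r(t,x)=r^{-\lambda}v(r^\theta t,rx)
$$
solves \eqref{eq} with source $r^{2-\lambda}f(r^\theta t,rx)$. We set $R=e^{1/\ep^2}$.

\begin{proposition}\label{key}
The following holds if $\ep$ is small, depending only on $d$. Let $v$ solve \eqref{eq} in $G_R^\theta$ with $|f|\le R^{-2}$, and assume that
$$
\sup_{G^\theta_r}|v|\le r^\lambda\quad\text{for }1\le r\le R,\qquad |v(0,0)|+|\nabla v(0,0)|\le\frac12 .
$$
Then $\sup_{G_1}|v|<1$.
\end{proposition}

\begin{proof}
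Suppose there is a sequence of such solutions with $\ep\to0$ and $\sup_{G_1}|v|=1$. We omit the index. All limits are taken along subsequences.

\smallskip
\noindent\textit{Step 1. The solution is almost a polynomial at each scale.}
Let $r\in[1,\sqrt R]$, possibly varying along the sequence. Then $v_r$ is defined in $G^\theta_{R/r}$, its source is at most $R^{-1}$, and
\begin{equation}\label{growth}
|v_r(t,x)|\le\max\{1,|x|,|t|^{1/\theta}\}^\lambda .
\end{equation}
By Theorem \ref{T1}, $v_r$ and $\nabla v_r$ converge locally uniformly in $(-\infty,0]\times\R^d$. The limit is caloric and has quadratic growth. Hence it has the form
$$
c+p\cdot x+P_A(t,x),\qquad P_A(t,x)=\tfrac12x\cdot Ax+t\tr A .
$$
If $r=1$, then $|c|+|p|\le1/2$ while the supremum over $G_1$ equals $1$, so $A\neq0$. If $r\to\infty$, then $c=0$ and $p=0$, because $|v_r(0,0)|+|\nabla v_r(0,0)|\le r^{1-\lambda}$.

\smallskip
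\noindent\textit{Step 2. Drift of the Hessian.}
Let $\Gamma(x)=(4\pi)^{-d/2}e^{-|x|^2/4}$, and let $\zeta\in C_c^\infty(B_1)$ equal $1$ in $B_{1/2}$. For $1\le r\le\sqrt R$ define
$$
A_\ep(r)=\int\zeta(rx/R)\,b(v_r(-1,x))\,D^2\Gamma(x)\,dx .
$$
In the situation of Step 1, $A_\ep(r)\to A$. The function $U=b(v_r(-1,\cdot))$ satisfies, in the sense of distributions,
$$
r\partial_rU=-\frac\lambda mU+x\cdot\nabla U-\theta\,\Delta v_r(-1,\cdot)+O(R^{-1}),
$$
where the last term is the source. Moreover $-\dv(x\,\partial_{ij}\Gamma)=2\Delta\partial_{ij}\Gamma+2\partial_{ij}\Gamma$. Derivatives of the cutoff are supported in $|x|\ge\sqrt R/2$, and by \eqref{growth} they contribute $O(R^{-1})$. Therefore $A_\ep$ is Lipschitz and, for almost every $r$,
\begin{equation}\label{drift}
\begin{split}
rA_\ep'(r)={}&\Big(2-\frac\lambda m\Big)A_\ep(r)\\
&+\int\zeta(rx/R)\,\big(2b(v_r)-\theta v_r\big)(-1,x)\,\Delta D^2\Gamma\,dx+O(R^{-1}).
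\end{split}
\end{equation}
As $\ep\to0$,
$$
\frac{2-\lambda/m}{\ep}\to2+\kappa,\qquad\frac{2b(s)-\theta s}{\ep}\to2s-2s\log|s| .
$$
The second limit is locally uniform in $s$, and the quotient is bounded by $C(1+s^2)$. In particular $|A_\ep|\le C$ and $|rA_\ep'|\le C\ep$.

\smallskip
\noindent\textit{Step 3. The limit equation.}
The functions $\sigma\mapsto A_\ep(e^{\sigma/\ep})$ are defined on $[0,1/(2\ep)]$, and they are uniformly bounded and uniformly Lipschitz. They converge locally uniformly to a bounded function $A(\sigma)$ on $[0,\infty)$. By Step 1, $A(0)\neq0$. For each $\sigma>0$ the rescalings $v_{e^{\sigma/\ep}}$ converge to $P_{A(\sigma)}$, since this is their only possible limit. Divide \eqref{drift} by $\ep$, and note that $\int P_A\,\Delta D^2\Gamma\,dx=0$. Dominated convergence gives
\begin{equation}\label{lim}
A'=(2+\kappa)A-2\int(P_A\log|P_A|)(-1,x)\,\Delta D^2\Gamma\,dx .
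\end{equation}

To compute the integral for $A\ne0$, put $x=\sqrt2Z$. Then $P_A(-1,x)=X_A$. Let $F=X_A\log|X_A|$ and $H=Z\otimes Z-I$. The integral equals $\frac14\E[H\,\Delta_ZF]$, with $\Delta_ZF$ understood as a distribution. The operator $\Delta_Z-Z\cdot\nabla$ is symmetric for the Gaussian measure and maps $H$ to $-2H$. Also $F\in W^{1,1}_{loc}$, and
$$
Z\cdot\nabla F=2(X_A+\tr A)(1+\log|X_A|).
$$
Using $\E H=0$ and $\E[HX_A]=2A$, we find
$$
\E[H\,\Delta_ZF]=\E\big[H(Z\cdot\nabla F-2F)\big]=4A+2(\tr A)\mathcal H(A).
$$
Thus \eqref{lim} is exactly \eqref{slow}. This contradicts Lemma \ref{ode}.
\end{proof}

Proposition \ref{key} propagates the growth estimate down to the scale at which the value or the gradient at the center becomes visible.

\begin{proposition}\label{envelope}
Let $\ep$ be as in Proposition \ref{key}. Let $v$ solve \eqref{eq} in $G_R^\theta$, with $|v|\le1$, $|f|\le R^{-2}$ and $|v(0,0)|+|\nabla v(0,0)|\le1/2$. Define $r_\star\in(0,1]$ by
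\begin{equation}\label{rstar}
r_\star^{-\lambda}|v(0,0)|+r_\star^{1-\lambda}|\nabla v(0,0)|=\frac12,
\end{equation}
and put $r_\star=0$ if $v$ and $\nabla v$ both vanish at the origin. Then
\begin{equation}\label{env}
\sup_{G_r^\theta}|v|\le r^\lambda\qquad\text{for all }r\in(0,R]\text{ with }r\ge r_\star .
\end{equation}
\end{proposition}

\begin{proof}
The inequality holds for $1\le r\le R$. If \eqref{env} fails, let $\bar r$ be the least number such that the inequality holds on $[\bar r,R]$. Then $r_\star<\bar r\le1$, and by continuity there is equality at $\bar r$. The function $v_{\bar r}$ satisfies the hypotheses of Proposition \ref{key}, but $\sup_{G_1}|v_{\bar r}|=1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Normalize the solution at $(t_0,x_0)$, apply Proposition \ref{envelope} with $r_\star=0$, and scale back. This gives the estimate for small $\rho$. For the remaining $\rho$ it follows from the boundedness of $u$.
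\end{proof}

\section{Simple zeros and the proof of Theorem \ref{T3}}\label{reg}

In this section $\ep$ is fixed, and constants may depend on it. We take $\ep$ so small that Proposition \ref{key} applies, that Theorem \ref{T1} holds with $\alpha=3/4$, and that $\ep<1/(d+3)$.

We begin with the linear operator
$$
\mathcal Lw=b'(y_d)\,w_t-\Delta w,\qquad y=(y',y_d)\in\R^d .
$$
It is homogeneous under the dilations $(t,y)\mapsto(r^{2-\ep}t,ry)$. It annihilates the space $\mathcal P$ spanned by the affine functions and by
$$
\Theta(t,y)=t+\frac{|y_d|^{2-\ep}}{2-\ep}.
$$

\begin{lemma}\label{linear}
{\rm(a)} For bounded $F$ and $g$, the problem $\mathcal Lw=\dv F+g$ in $G_1$, with $w=0$ on the parabolic boundary, has a weak solution with $\|w\|_\infty\le C(\|F\|_\infty+\|g\|_\infty)$.

{\rm(b)} If $\mathcal Lh=0$ weakly in $G_1$ and $|h|\le1$, there is $P\in\mathcal P$, with coefficients bounded by $C$, such that $|h-P|\le C\rho^2$ in $G_\rho^{2-\ep}$ for all $\rho\le1/4$.
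\end{lemma}

\begin{proof}
The weight $b'(y_d)$ is independent of time, is at least $1/2$ in $G_1$, and belongs to $L^{d+2}$. Existence follows by the variational method in the weighted $L^2$ space. Testing with $(\pm w-k)_+$ and using the lower bound on the weight gives the same level set inequalities as for the heat equation. This proves (a).

For (b), let $\omega=|h|^{k/2}$ with $k\ge2$, and let $\zeta$ be a cutoff function. The energy inequality and the parabolic Sobolev inequality give
$$
\|\zeta\omega\|^2_{L^{2+4/d}}\le Ck^2\big(1+\|\zeta\|_{C^1}^2\big)\int_{\operatorname{supp}\zeta}b'(y_d)\,\omega^2 .
$$
By H\"older's inequality, the integral is at most $C\|\omega\|^2_{L^{2+2/(d+1)}(\operatorname{supp}\zeta)}$. Since $2+2/(d+1)<2+4/d$, Moser's iteration applies and bounds solutions locally by their $L^2$ norm.

Testing with $\zeta^2h$ and $\zeta^2h_t$ bounds $\nabla h$ and $h_t$ in $L^2_{loc}$, and difference quotients in $t$ and $y'$ are again solutions. By induction, all derivatives of $h$ in $(t,y')$ are locally bounded. Each such derivative $\tilde h$ satisfies $\partial_d^2\tilde h=b'(y_d)\tilde h_t-\Delta_{y'}\tilde h$, and so it is Lipschitz in $y_d$ too.

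Let $c=h_t(0,0)$ and $\bar h=h-c\,\Theta$. Then $\bar h_t=O(|y|+|t|)$. At $t=0$, $y'=0$, the function
$$
\partial_d^2\bar h=b'(y_d)(h_t-c)-\Delta_{y'}h
$$
is bounded. Finally $\nabla_{y'}\bar h$ is Lipschitz. Hence $\bar h$ differs from an affine function by $O(|y|^2+|t||y|+t^2)$, which is $O(\rho^2)$ in $G^{2-\ep}_\rho$.
\end{proof}

\begin{proposition}[Simple zeros]\label{simple}
Let $v$ solve \eqref{eq} in $G_1$ with $|v|,|f|\le1$. Suppose that $v(t_0,x_0)=0$ and $|\nabla v(t_0,x_0)|\ge1/4$ at a point of $G_{1/4}$. Then, for $0<r\le1/4$,
$$
|v(t,x)-\nabla v(t_0,x_0)\cdot(x-x_0)|\le Cr^{2-\ep}\qquad\text{in }(t_0,x_0)+G_r^{2-\ep}.
$$
\end{proposition}

\begin{proof}
Only small $r$ need to be considered. Translate, rotate, and apply \eqref{scal} with a small fixed radius $r_0$ and $M=r_0|\nabla v(t_0,x_0)|$. By Theorem \ref{T1}, we may then assume that $(t_0,x_0)=(0,0)$, that $\nabla v(0,0)=e_d$, and that $v-x_d$ is small in $C^{1+3/4}(G_2)$. Define $w$ in $G_1$ by
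$$
v(t,y',w(t,y))=y_d .
$$
Then $\nabla v=(-\nabla_{y'}w,1)/\partial_dw$ and $w_t=-v_t\,\partial_dw\in L^2$, by Lemma \ref{energy}. Since $\partial_dv\ge1/2$, we have $b'(v)\in L^2$, so that $\partial_tb(v)=b'(v)v_t\in L^1$. Test \eqref{eq} with $\psi(t,x',v(t,x))$, where $\psi\in C^\infty_c$, and change variables. This gives, in the weak sense,
$$
b'(y_d)\,w_t=\dv\mathbf A(\nabla w)-\tilde f\,\partial_dw,\qquad\mathbf A(p)=\Big(p',-\frac{1+|p'|^2}{p_d}\Big),
$$
where $\tilde f$ is $f$ in the new variables. Now $D\mathbf A(e_d)=I$, and in $G_r^{2-\ep}$
$$
|\nabla w-e_d|\le Cr^{\frac34(1-\frac\ep2)}\le Cr^{1/2}.
$$
Consequently
$$
\mathcal Lw=\dv F+g,\qquad\text{with}\quad|F|\le Cr,\quad|g|\le C\quad\text{in }G_r^{2-\ep}.
$$
By Lemma \ref{linear}(a) and scaling, $w$ differs in $G^{2-\ep}_r$ by at most $Cr^2$ from a solution of $\mathcal Lh=0$.

Let $\gamma=2-\ep/2$, and suppose that $|w-P|\le Kr^\gamma$ in $G_r^{2-\ep}$ for some $P\in\mathcal P$. Lemma \ref{linear}(b), applied to $h-P$, gives $P'\in\mathcal P$ with
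$$
|w-P'|\le C\rho^2Kr^\gamma+Cr^2\le K(\rho r)^\gamma\qquad\text{in }G^{2-\ep}_{\rho r},
$$
if first $\rho$ is chosen small and then $K$ large. We iterate, starting from $r=1$ and $P=0$. At the scale $r=\rho^k$, the constant term, the slope and the coefficient of $\Theta$ change by $O(r^\gamma)$, $O(r^{\gamma-1})$ and $O(r^{\ep/2})$ respectively. These increments are summable. Hence $|w-P_\infty|\le Cr^\gamma$ in $G_r^{2-\ep}$ for some $P_\infty\in\mathcal P$ with bounded coefficients.

The affine part of $P_\infty$ must be $y_d$, so $|w-y_d|\le Cr^{2-\ep}$ in $G_r^{2-\ep}$. Since $|v|\le Cr$ in $G_r^{2-\ep}$, returning to the original variables gives $|x_d-v|\le Cr^{2-\ep}$ there.
\end{proof}

The next lemma covers all scales below $r_\star$.

\begin{lemma}\label{nondeg}
Let $v$ solve \eqref{eq} in $G_1$, with $|v|,|f|\le1$ and $|v(0,0)|+|\nabla v(0,0)|=1/2$. Then for $(t,x)\in G_1$,
\begin{equation}\label{point}
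\begin{gathered}
|v(0,x)-v(0,0)-\nabla v(0,0)\cdot x|\le C|x|^{2-\ep},\\
|u(t,0)-u(0,0)|\le C|t|^{1/m}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
It suffices to consider small $x$ and $t$. Let $s=|v(0,0)|$, and fix a small constant $s_0$. If $s\ge s_0$, then by Theorem \ref{T1} the equation is uniformly parabolic in a fixed neighborhood of the origin, and \eqref{point} follows from (A2). If $s=0$, it follows from Proposition \ref{simple}.

Let $0<s<s_0$. By Theorem \ref{T1} there is a zero $(0,\bar x)$ of $v$ with $|\bar x|\le Cs$ and $|\nabla v(0,\bar x)|\ge1/4$. Proposition \ref{simple} gives an affine $\ell$ such that $\phi=v-\ell$ satisfies
\begin{equation}\label{far}
|\phi|\le Cr^{2-\ep}\quad\text{in }G^{2-\ep}_r,\qquad s\le r\le1/4 .
\end{equation}
Consider
$$
\tilde v(t,x)=\frac{v(s^{2-\ep}t,sx)}{s},\qquad\tilde\phi(t,x)=\frac{\phi(s^{2-\ep}t,sx)}{s^{2-\ep}} .
$$
By Theorem \ref{T1}, $\tilde v$ has a uniform modulus of continuity in $G_1$, and $|\tilde v(0,0)|=1$. Thus $1/2\le|\tilde v|\le2$ in a fixed cylinder $G_{2c}$. There $\tilde\phi$ is bounded and solves
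$$
b'(\tilde v)\tilde\phi_t-\Delta\tilde\phi=s^\ep f(s^{2-\ep}t,sx).
$$
By (A2), $\tilde\phi$ is bounded in $C^{1+1/m}(G_c)$.

This gives the first estimate in \eqref{point} for $|x|\le cs$, and also $|\nabla\phi(0,0)|\le Cs^{1-\ep}$. Together with \eqref{far}, the latter bound gives the first estimate for $|x|\ge cs$.

For $|t|\le c^2s^{2-\ep}$, we use \eqref{b} and the time regularity of $\tilde\phi$ to get
$$
|u(t,0)-u(0,0)|\le Cs^{-\ep}s^{2-\ep}\Big(\frac{|t|}{s^{2-\ep}}\Big)^{1-\ep}=Cs^{\ep(1-\ep)}|t|^{1/m}.
$$
For larger $|t|$, \eqref{far} gives $|v(t,0)-v(0,0)|\le C|t|$, and we apply the first inequality in \eqref{b}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Normalize the solution at an arbitrary point of $G_{3/4}$, so that Proposition \ref{envelope} applies. We claim that \eqref{point} holds in $G_1$, with a constant independent of $r_\star$.

\smallskip
\noindent\textit{Case 1. $|x|\ge r_\star$, respectively $|t|\ge r_\star^\theta$.}
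By \eqref{rstar} and \eqref{env},
$$
|v(0,x)|+|v(0,0)|+|\nabla v(0,0)||x|\le2|x|^\lambda\le2|x|^{2-\ep},
$$
and
$$
|v(t,0)|+|v(0,0)|\le2|t|^{\lambda/\theta}\le2|t| .
$$
These inequalities imply \eqref{point}.

\smallskip
\noindent\textit{Case 2. $|x|<r_\star$, respectively $|t|<r_\star^\theta$.}
By \eqref{rstar} and \eqref{env}, Lemma \ref{nondeg} applies to $v_{r_\star}$. Scaling back, we obtain
\begin{align*}
|v(0,x)-v(0,0)-\nabla v(0,0)\cdot x|&\le Cr_\star^{\lambda-(2-\ep)}|x|^{2-\ep},\\
|u(t,0)-u(0,0)|&\le Cr_\star^{(\lambda-\theta)/m}|t|^{1/m}.
\end{align*}
Both powers of $r_\star\le1$ are positive, and the claim follows.

\smallskip
Thus, at every point of $G_{3/4}$, the function $v(t,\cdot)$ has a first order Taylor expansion with remainder $O(|x|^{1+1/m})$, with a uniform constant. This implies \eqref{main2}. The time estimate in \eqref{main1} is the second inequality in \eqref{point}. The space estimate follows from the bound on $\nabla v$ and \eqref{b}.

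It remains to check optimality. The solution of \eqref{wave} is given by $s=\int_0^{V(s)}(1+b(\tau))^{-1}d\tau$ for $|V|<1$. The function $v=V(x_1+t)$ is $C^1$, and $\partial_1v=1+b(v)$. Hence $\Delta v=\partial_1b(v)=\partial_tb(v)$, and $v$ is a solution with $f=0$ near the origin. As $x_1+t\to0$,
$$
u=\partial_1v-1=(1+o(1))\,|x_1+t|^{1/m}\operatorname{sgn}(x_1+t).
$$
So none of the exponents in \eqref{main1} and \eqref{main2} can be increased.
\end{proof}

\end{document}
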